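\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\cl}{\overline}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathtt{K}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fib}{fib}
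\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maindef}[mainthm]{Definition}
\newtheorem{mainrem}[mainthm]{Remark}
\numberwithin{equation}{section}

\title{The Breuil--M\'ezard conjecture for function fields when $l=p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K=\F_q(\!(t)\!)$ have characteristic $p$, and suppose that $p\nmid 6n$. With $p$-adic coefficients, Langlands parameters for $\GL_n(K)$ come from $(\vp,\nabla)$-modules. We construct potentially semistable deformation rings for the indecomposable $(\vp,\nabla)$-modules with generic slopes $0,1,\dots,n-1$. We prove that their special fibers satisfy the geometric Breuil--M\'ezard identities, with effective cycles, in every such rank and for every inertia type, tame or wild. The proof compares these rings with Hida families on a division algebra over a rational function field.
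\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Introduction}

Let $K$ be a local field with residue field $k=\F_q$ of characteristic $l$, and put $\K=\GL_n(\mO_K)$. Our coefficients lie in a large finite extension $L/\Q_p$, with integers $\mO$, uniformizer $\lambda$ and residue field $\F$. The Breuil--M\'ezard conjecture \cite{BM}, in the geometric form of Emerton--Gee \cite{EG}, concerns the rings $R^\tau$ which parametrize lifts of inertia type $\tau$ of a fixed mod $\lambda$ parameter. It asks for cycles $Z_{\cl\sigma}$, indexed by the irreducible $\F$-representations of $\K$, such that for all $\tau$
$$Z(R^\tau/\lambda)=\sum_{\cl\sigma}n_{\cl\sigma}(\tau)\,Z_{\cl\sigma}.$$
Here $n_{\cl\sigma}(\tau)$ is the multiplicity of $\cl\sigma$ in the reduction of the representation of $\K$ attached to $\tau$.

The original setting is $K/\Q_p$, where one also fixes Hodge--Tate weights. The case of $\GL_2(\Q_p)$ was treated by Kisin \cite{Ki1} and Pa\v{s}k\=unas \cite{Pa}. For general $K/\Q_p$ and the weights $0,\dots,n-1$, the potentially crystalline conjecture is known for $n=2$, $p>2$ by Gee--Kisin \cite{GK}, and for $n=3$, $p>3$ by the recent work of Bartlett--Le Hung--Levin \cite{BLL}. In higher rank there are results for generic tame types \cite{LLLM,FLH}, but we know of none in the literature which covers all types. When $l\ne p$, an analog for all $n$ was proved by Shotton \cite{Sh} for $K/\Q_l$, and by Yao \cite{Yao} for function fields.

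In this paper we formulate and prove a version of the conjecture in the remaining case, where $K=k(\!(t)\!)$ and $l=p$. Its representation theory is that of the original conjecture: infinitely many types reduce to combinations of finitely many Serre weights, which are the irreducible representations of $\GL_n(k)$ in the defining characteristic. The Galois side has to be changed, because automorphic forms over a function field of characteristic $p$ give $F$-isocrystals \cite{Abe}, and only those of slope zero are Galois representations. Throughout the paper we assume that
$$n\ge2,\qquad p\nmid 6n.$$

The setup is as follows. Let $\mO_\mE$ be the $p$-adic completion of $\mO(\!(t)\!)$, let $\mE=\mO_\mE[1/p]$, and let $\vp(t)=t^q$. An $F$-isocrystal on $\spec K$ is a $(\vp,\nabla)$-module over $\mE$. We consider those with slopes $0,1,\dots,n-1$. This is the lowest Newton polygon allowed by the integrality of Hecke operators, and it takes the place of the Hodge--Tate weights. Put
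$$U\Big(\sum a_mt^m\Big)=\sum a_{qm}t^m.$$

\begin{maindef}
A \emph{parameter} over $\mO$ (resp.\ over $\F$) is a tuple $\rho=(f_1,\dots,f_n)$ of units of $\mO_\mE$ (resp.\ of $\F(\!(t)\!)$), such that the ratios $H_i=f_{i+1}/f_i$ satisfy $U(H_i)=1$. We identify two tuples which differ by a common factor $\vp(g)/g$.
\end{maindef}

Parameters over $\mO$ classify the indecomposable $(\vp,\nabla)$-modules $M_\rho$ with slopes $0,\dots,n-1$ (Corollary \ref{cor:param}). Each such module therefore has a canonical reduction. The $f_i$ describe the characters $\epsilon_i$ of $G_K$ in its slope filtration. If $M_\rho$ is overconvergent, which is the analog of being de Rham, then it has a Weil--Deligne representation $\WD(\rho)$. As in \cite{Yao}, the \emph{Galois inertia type} of $\rho$ is the restriction of $\WD(\rho)$ to inertia together with the monodromy operator.

Fix any parameter $\cl\rho$ over $\F$, and let $\chi$ be the Teichm\"uller lift of $\cl\epsilon_1\cdots\cl\epsilon_n$. By a \emph{lift} of $\cl\rho$ we mean a parameter over the integers of a finite extension of $L$ which reduces to $\cl\rho$ and has $\epsilon_1\cdots\epsilon_n=\chi$. Lift the coefficients of $\cl H_i$ by Teichm\"uller representatives to get $\widetilde H_i$. Since $p\nmid n$, a lift is determined by the series
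\begin{equation}\label{eq:coord}
H_i=\widetilde H_i+\sum_{q\nmid m}z_{i,m}t^m\qquad(1\le i<n).
\end{equation}
The space of lifts of a given type is infinite dimensional, as one expects by thinking of $K$ as an infinitely ramified $p$-adic field. We exhaust it by the slices on which $z_{i,m}=0$ for $m>N$. Put
$$R_N=\mO[\![z_{i,m}:m\le N]\!],\qquad d_i=-\ord_t\cl H_i,\qquad r_N=\sum_{i=1}^{n-1}\big(d_i+N-\lfloor N/q\rfloor\big).$$
The ring $R_N$ is not noetherian, since $m$ is unbounded below. Our first result is a counterpart of Kisin's theorem \cite{Ki2} on potentially semistable deformation rings.

\begin{mainthm}[Theorem \ref{thm:rings}]
Fix a Galois inertia type $\tau$, and let $N$ be large. The closure of the overconvergent points of $R_N$ with the same action of inertia as $\tau$ is noetherian, and is flat over $\mO$ of pure relative dimension $r_N$. Let $\spec R_N^\tau$ be the reduced union of its components whose general point has type $\tau$. Then $R_N^\tau\neq0$ if and only if $\cl\rho$ has an overconvergent lift of type $\tau$.
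\end{mainthm}

Let $\mathrm R^\chi_L(\K)$ and $\mathrm R^\chi_\F(\K)$ be the Grothendieck groups of finite dimensional smooth representations of $\K$ with central character $\chi$. Following \cite{Sh,Yao}, let $m(\sigma,\tau)=\dim\Hom_\K(\sigma,\pi_\tau)$, where $\pi_\tau$ is any irreducible generic representation of type $\tau$, and put
$$\cyc_N(\sigma)=\sum_\tau m(\sigma,\tau)\,Z(R_N^\tau).$$
Our main result says that this cycle map descends to characteristic $p$.

\begin{mainthm}[Theorem \ref{thm:main}]\label{thm:intro}
For large $N$ there are homomorphisms $\cl{\cyc}_N$ from $\mathrm R^\chi_\F(\K)$ to the group of $r_N$-dimensional cycles of $R_N/\lambda$ with the following properties.
\begin{enumerate}
\item For each $\sigma\in\mathrm R_L^\chi(\K)$ we have $\red(\cyc_N(\sigma))=\cl{\cyc}_N(\red\sigma)$ for all large $N$.
\item The cycle $Z_{\cl\sigma}=\cl{\cyc}_N(\cl\sigma)$ is effective for every Serre weight $\cl\sigma$.
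\end{enumerate}
\end{mainthm}

\begin{maincor}[Corollary \ref{cor:classical}]
The Hilbert--Samuel multiplicity of $R_N^\tau/\lambda$ has a constant value $e(\cl\rho,\tau)$ for large $N$. There are integers $\mu_{\cl\sigma}(\cl\rho)\ge0$, not all zero, such that
$$e(\cl\rho,\tau)=\sum_{\cl\sigma}n_{\cl\sigma}(\tau)\,\mu_{\cl\sigma}(\cl\rho)$$
for every $\tau$ with determinant $\chi$. A lift of type $\tau$ exists exactly when this sum is nonzero.
\end{maincor}

Roughly speaking, the proof has a local and a global part. Locally, an eigenvector of Dwork's operator generates the semistable lattice whenever there is one. This turns potential semistability into explicit equations. Modulo $\lambda$ these equations make the $H_i$ meromorphic and constrain their divisors, which bounds the dimension from above. The matching lower bound is the index of a Toeplitz operator.

Globally, we test local cycles against automorphic forms, as in \cite{Ki1,GK,EG,Sh,Yao}. All our residual parameters are reducible, so the usual Taylor--Wiles hypotheses fail. However, the units of a local function field have infinite $\Z_p$-rank. Hida families are therefore large enough to approximate the local deformation space to any order. Abe's theorem shows that all their classical points are automorphic, and this gives the identities on the Hida family. Finally we move the Hida family to the slice $R_N$ by a homotopy over the closed unit disc.

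\begin{mainrem}
The condition on slopes is imposed over $\mE$, and does not ask that $\WD(\rho)$ be ordinary. For example, every $\cl\rho$ has supercuspidal lifts (Corollary \ref{cor:classical}). We do not treat other Newton polygons over $\mE$, we do not compute the cycles $Z_{\cl\sigma}$, and we make no claim about $p$-adic fields.
\end{mainrem}

\begin{mainrem}
Several tools adapt known ideas. The normal form of Section \ref{sec:def} is a variant of the canonical coordinates of ordinary crystals \cite{DI}. The use of eigenvectors of Dwork's operator is modeled on Cherbonnier--Colmez \cite{CC}. Proposition \ref{prop:finite} plays the part which de Jong's finiteness conjecture \cite{dJ} plays in \cite{Yao}. Our ordinary automorphic forms are those of Hida theory, as in \cite{Ge}.
\end{mainrem}

\subsection{Organization of the paper}

Section \ref{sec:def} describes deformations of $(\vp,\nabla)$-modules. In Section \ref{sec:pst} we construct the rings $R_N^\tau$ and find their dimension. In Section \ref{sec:BM} we reduce the main theorem to an inequality, Proposition \ref{prop:main}. In Section \ref{sec:global} we approximate $\cl\rho$ by a global parameter and study its deformation ring. In Section \ref{sec:hida} we compare this ring with automorphic forms and finish the proof.

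\section{Deformations of $(\vp,\nabla)$-modules}\label{sec:def}

\subsection{Notation and standard facts}

We fix $k\subset\F$ and enlarge $L$ whenever necessary. This is harmless, since extension of scalars is injective on cycles. Let $\mE^+=\mO[\![t]\!][1/p]$. Let $\mR$ be the Robba ring, $\mE^\dagger\subset\mE$ its bounded subring, and $\mR^+$ the ring of functions on the open disc. Thus $\mE^\dagger\cap\mR^+=\mE^+$ and $\mE^\dagger+\mR^+=\mR$.

The operators $\vp$, $U$ and $\partial=t\,d/dt$ are linear over the coefficients. On a $(\vp,\nabla)$-module, $\nabla$ is the derivation over $\partial$, so $\nabla\vp=q\vp\nabla$. Dwork's operator is $\psi(\sum_{a=0}^{q-1}t^a\vp(m_a))=m_0$. Slopes are normalized so that $q$ has slope $1$. We use the following facts.

\begin{itemize}
\item[(F1)] By Taylor's formula, the categories of $(\vp,\nabla)$-modules do not depend on the lift of Frobenius and are functorial in $K$. Over $\mE$ there is a slope filtration with increasing slopes, and modules of slope zero correspond to representations of $G_K$. The same holds for convergent $F$-isocrystals with constant slopes on a smooth curve \cite{Ka}. In particular a unit $f$, taken modulo all $\vp(g)/g$, amounts to a character.
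\item[(F2)] Base change from $\mE^\dagger$ to $\mE$ is fully faithful, and so is the functor from overconvergent to convergent $F$-isocrystals \cite{Ke1}. We call $M$ \emph{overconvergent} if it comes from a module $M^\dagger$ over $\mE^\dagger$. By uniqueness and Galois descent, this can be tested after a finite separable extension of $K$.
\item[(F3)] Modules over $\mR$ become unipotent over a finite separable extension, and correspond to Weil--Deligne representations \cite{Ke2,Ma}. We call an overconvergent $M$ \emph{semistable} if $M^\dagger\otimes\mR$ is unipotent. This holds if and only if $M$ has a $\nabla$-stable $\mE^+$-lattice $\fM^{\rm st}$ with $\vp^*\fM^{\rm st}=\fM^{\rm st}$ \cite[\S6]{Ke2}. The lattice is unique, and is an exact tensor functor of $M$. The Weil--Deligne representation is $D=\fM^{\rm st}/t$, and $\fM^{\rm st}\otimes\mR^+=D\otimes\mR^+$.
\item[(F4)] If an overconvergent $M$ has the same slopes as its Weil--Deligne representation, then its slope filtration descends to $M^\dagger$ \cite[\S5.5]{Ke3}.
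\item[(F5)] Fix a finite Galois extension $K'/K$. The moduli space of framed Weil--Deligne representations which are trivial on $I_{K'}$ is reduced, with or without fixed determinant. Call $D$ \emph{non-degenerate} if $\Hom(D,D(1))=0$ over $K'$. Such points are smooth and form a dense open set containing all pure points. The Galois inertia type is locally constant on this set. Every point of type $\tau$ lies on a component whose general point has type $\tau$. See \cite[\S1.3]{BLGGT}, \cite[\S2]{BG} and \cite[\S3]{Sh}.
\end{itemize}

\subsection{A normal form}

Let $\mB$ be a $p$-adically complete flat $\mO$-algebra with a unit $t$ and operators $\vp,\partial$ as above, such that $\mB=\bigoplus_{a=0}^{q-1}t^a\vp(\mB)$. Then $U$ is defined on $\mB$. We write $\Phi$ and $\Omega$ for the matrices of $\vp$ and $\nabla$ in a basis $e_1,\dots,e_n$, and we put $c^\eta=\mathrm{diag}(1,c,\dots,c^{n-1})$.

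\begin{lemma}\label{lem:normal}
Let $f_1,\dots,f_n\in\mB^\times$ and $H_i=f_{i+1}/f_i$. Consider $(\vp,\nabla)$-modules over $\mB[1/p]$ with $\Phi,\Omega$ upper triangular and $\Phi_{ii}=q^{i-1}f_i$.
\begin{enumerate}
\item A unique unipotent change of basis achieves $U(\Phi_{ij}/f_i)=0$ for all $i<j$.
\item The pairs $(\Phi,\Omega)$ so normalized correspond bijectively, by $\theta_i=\Omega_{i,i+1}$, to the tuples $\theta_i\in\mB[1/p]$ with $U(H_i\theta_i)=\theta_i$.
\item If all $\theta_i\in\mB$, then $\Omega$ is integral, $\Omega_{ij}\in p^{j-i-1}\mB$ for $i<j$, and $\Phi=(q/p)^\eta\,\Phi_0\,p^\eta$ with $\Phi_0\in\GL_n(\mB)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $h=j-i$ the height of the entry $(i,j)$. Replacing $e_j$ by $e_j+ge_i$ changes $U(\Phi_{ij}/f_i)$ by $q^{i-1}(g-q^hU(gf_j/f_i))$, and otherwise changes only entries of greater height. This expression is bijective in $g$, which proves (1).

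The relation $\nabla\vp=q\vp\nabla$ reads $\partial\Phi+\Omega\Phi=q\Phi\vp(\Omega)$. On the diagonal it determines $a_i=\Omega_{ii}$ by $(1-q\vp)a_i=-\partial f_i/f_i$. Write $\Phi_{ij}=q^{j-1}f_ib_{ij}$ and $\Omega_{ij}=q^{h-1}c_{ij}$ for $h>0$. The remaining equations are
\begin{equation}\label{eq:rec}
\big(\partial+q\vp(a_i-a_j)\big)b_{ij}+q^{h-1}\frac{f_j}{f_i}c_{ij}-\vp(c_{ij})=\sum_{i<s<j}\Big(b_{is}\vp(c_{sj})-q^{s-i-1}\frac{f_s}{f_i}c_{is}b_{sj}\Big).
\end{equation}
The operator $\partial+q\vp(a)$ acts on $t^s\vp(\mB)\cong\mB$ as $s+q(\partial+a)$. So it is bijective on $(\ker U)[1/p]$, and $q/p$ times its inverse is integral.

Apply $U$ to \eqref{eq:rec}, which kills the first term. For $h=1$ the result is $U(H_i\theta_i)=\theta_i$. For $h\ge2$ it determines $c_{ij}$. In both cases \eqref{eq:rec} then determines $b_{ij}\in\ker U$. This proves (2). If the $\theta_i$ are integral, induction gives $c_{ij}\in(p/q)^{h-1}\mB$ and $b_{ij}\in(p/q)^h\mB$, which is (3).
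\end{proof}

A diagonal change of basis $e_i\mapsto g_ie_i$ preserves the normalization. It multiplies $f_i$ by $\vp(g_i)/g_i$ and $\theta_i$ by $g_{i+1}/g_i$. So if all $\theta_i$ are units, we can make them equal to $1$, by a change of basis which is unique up to a common factor. For a parameter $\rho$ we let $M_\rho$ be the module with all $\theta_i=1$.

If some $\theta_i$ is zero, then by uniqueness $\Phi$ and $\Omega$ are block diagonal. If $\theta_i\ne0$, then the extension between the $i$-th and $(i+1)$-st graded pieces does not split. With (F1) this gives the following.

\begin{corollary}\label{cor:param}
The map $\rho\mapsto M_\rho$ is a bijection from parameters over $\mO$ to isomorphism classes of indecomposable $(\vp,\nabla)$-modules over $\mE$ with slopes $0,\dots,n-1$. Over an Artin local $L$-algebra, the deformations of $M_\rho$ with fixed determinant correspond to the deformations of $(H_i)$ with $U(H_i)=1$.
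\end{corollary}

\begin{lemma}\label{lem:ordinary}
Let $M$ be a module over $\mE$ with slopes $0,\dots,n-1$, possibly with coefficients in an Artin local $L$-algebra. If all the $\epsilon_i$ have finite order on inertia, then $M$ and its slope filtration are overconvergent.
\end{lemma}

\begin{proof}
After extending $K$ we may take the $f_i$ to be constants. Then $U(H_i\theta_i)=\theta_i$ forces the negative coefficients of $\theta_i$ to vanish, since they tend to zero. The recursion \eqref{eq:rec} now takes place in bounded power series.
\end{proof}

\subsection{The deformation space and its charts}

It will be useful to let the positive coefficients of $H_i$ vary modulo $\lambda$ too. For an $\mO$-algebra $A$ in which $p$ is nilpotent, let $\mX(A)$ be the set of tuples \eqref{eq:coord} in $A(\!(t)\!)$ with $z_{i,m}$ nilpotent for $m<0$. Let $\fn$ be the ideal generated by $\lambda$ and the $z_{i,m}$ with $m<0$.

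Fix $\delta\in\mO_\mE^\times$ which lifts $\prod\cl f_i$ and defines $\chi$. The ratios $H_i/\widetilde H_i$ lie in the uniquely $n$-divisible group $1+tA[\![t]\!]+\fn(\!(t)\!)$. So the condition $\prod f_i=\delta$ determines the $f_i$. The ring of Laurent series valued functions on $\mX$, which we call the universal ring, is flat and $p$-adically complete. Lemma \ref{lem:normal} applies to it and gives a universal module $M$. All operators below are defined over the universal ring and then specialized to $A$.

\begin{definition}
Let $B$ be $\mO[\![y_1,\dots,y_b]\!]$ or $\mO\langle y_0\rangle[\![y_1,\dots,y_{b-1}]\!]$, and let $N\ge0$. A \emph{chart of level $N$ with $b$ parameters} is a morphism
$$\mG=\Spf B[\![z_{i,m}:m\le N]\!]\longrightarrow\mX$$
which is the identity on the displayed coordinates. Thus the $z_{i,m}$ with $m>N$ are arbitrary functions on $\mG$. The \emph{standard chart} $\Spf R_N$ has $B=\mO$ and $z_{i,m}=0$ for $m>N$.
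\end{definition}

At an $A$-point of $\mG$ the displayed coordinates are nilpotent and almost all zero. We define charts of a product of several spaces $\mX$ in the same way.

\section{Potentially semistable deformation rings}\label{sec:pst}

\subsection{Equations for semistability}

Fix a finite Galois extension $K'=k'(\!(u)\!)$ of $K$ on which all the $\cl\epsilon_i$ are trivial. Let $I$ be its inertia group, and let $q'=q^\kappa=\#k'$. A prime will denote the analog over $K'$ of an object over $K$. Lift the expansion of $t$ to an element of $u^{\#I}W(k')[\![u]\!]^\times$.

For $x\in\mX(A)$ put $M'=M\otimes A(\!(u)\!)$. Its connection is $\nabla'=\beta\nabla$, where $\beta=d\log t/d\log u$. Its Frobenius $\vp'$, for the lift $u\mapsto u^{q'}$, has matrix
$$\Phi\,\vp(\Phi)\cdots\vp^{\kappa-1}(\Phi)\,E.$$
The Taylor matrix $E$ is congruent to $1$ modulo $p$, because $\Omega$ is integral and $p$ is odd. For $g\in I$, choose a lift of $g(u)$ in $uW(k')[\![u]\!]$ with Teichm\"uller leading coefficient. Taylor's formula turns the action of $g$ into an operator $\widetilde g$ on $M'$ which is semilinear for this substitution. Since $\chi$ is trivial over $K'$, a fixed horizontal basis identifies $\bigwedge^nM'$ with $A(\!(u)\!)$.

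Let $\psi_i$ be Dwork's operator on $\bigwedge^iM'$, multiplied by $q'^{\,(n-1)+\dots+(n-i)}$. Let $e_{\rm top}=e_{n-i+1}\wedge\dots\wedge e_n$, and let $m_{\rm top}$ be the coefficient of $e_{\rm top}$ in $m$. By Lemma \ref{lem:normal}(3), $\Phi^{-1}=p^{-\eta}\Phi_0^{-1}(q/p)^{-\eta}$ with $\Phi_0$ triangular. Hence $\psi_i$ is integral, and
\begin{equation}\label{eq:psi}
\psi_i(m)\equiv U'(m_{\rm top}/F_i)\,e_{\rm top}\pmod p,\qquad F_i=\prod_{j>n-i}\ \prod_{a=0}^{\kappa-1}\vp^a(f_j).
\end{equation}
Put $C_i=u^{-1}\psi_iu$ and $C=u^{-1}U'u$, so that $C_0=C_n=C$. Every series $g$ satisfies
\begin{equation}\label{eq:cartier}
g=\sum_{a=0}^{q'-1}u^a\,\vp'\big(C(u^{q'-1-a}g)\big).
\end{equation}
We call a universal series \emph{distinguished} if modulo $\fn$ it is a fixed power of $u$ times a unit of $A[\![u]\!]$. Such a series is a unit of $A(\!(u)\!)$.

\begin{lemma}\label{lem:vector}
The operator $1+\psi_1$ has a right inverse. There is a universal vector $\bv\in M'$ with $C_1\bv=-\bv$, such that $\bv\equiv v_ne_n$ modulo $\lambda$ with $v_n$ distinguished.
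\end{lemma}

\begin{proof}
The operator $1+U'$ has a right inverse, given by $\sum_{a\ge0}(-U')^a$ on negative powers of $u$, by $1/2$ on constants, and by $-\sum_{a\ge1}(-\vp')^a$ on positive powers. It kills $\sum_{a\ge0}(-1)^au^{q'^a}$.

Since $\cl\epsilon_n$ is trivial over $K'$, we have $F_1\equiv\vp'(g)/g$ modulo $\fn$ for some distinguished $g$. By \eqref{eq:psi}, $1+\psi_1=P+Q$, where $Q\equiv0$ modulo $\fn$, and $P$ acts as $g^{-1}(1+U')g$ on the last coordinate and as the identity on the others. Let $S$ be a right inverse of $P$. Then $P+Q=P(1+SQ)$, and we take
$$u\bv=(1+SQ)^{-1}\Big(g^{-1}\sum_{a\ge0}(-1)^au^{q'^a}e_n\Big).$$
The other coordinates of $\bv$ vanish modulo $\lambda$ by \eqref{eq:psi}.
\end{proof}

Put $\bv_j=\nabla'^j\bv$. Modulo $\lambda$ the matrix $\Omega$ is bidiagonal, so
\begin{equation}\label{eq:cyclic}
\bv_j\equiv\beta^jv_ne_{n-j}\pmod{\lambda,\ e_{n-j+1},\dots,e_n}.
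\end{equation}
Thus $\bv_0,\dots,\bv_{n-1}$ is a basis of $M'$, and $W=\bv_0\wedge\dots\wedge\bv_{n-1}$ is distinguished.

\begin{definition}
Let $\fM\subset M'$ be the smallest $A[\![u]\!]$-submodule which contains $\bv$ and is stable under $C_1$, $\nabla'$ and all $\widetilde g$. Let $\fM_i\subset\bigwedge^iM'$ be the smallest $C_i$-stable $A[\![u]\!]$-submodule containing the image of $\bigwedge^i\fM$. We define $\mX^{K'}\subset\mX$ by the conditions
\begin{equation}\label{eq:closed}
\fM_i\wedge{\textstyle\bigwedge^{n-i}}\fM\subset A[\![u]\!]\qquad(1\le i<n).
\end{equation}
\end{definition}

These modules are topologically spanned by universal expressions in $\bv$. Hence $\mX^{K'}$ is closed in $\mX$, and is cut out by the negative coefficients of a family of universal series.

\begin{proposition}\label{prop:points}\leavevmode
\begin{enumerate}
\item Let $B^\circ$ be an order in a finite local $L$-algebra $B$. A point $x\in\mX(B^\circ)$ lies in $\mX^{K'}$ if and only if $M_x[1/p]$ is overconvergent and is semistable over $K'$. In that case $\fM[1/p]=\fM^{\rm st}$.
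\item Let $R$ be a noetherian adic ring, formally of finite type over $\mO$, with a point of $\mX^{K'}$. Then $D=(\fM/u\fM)[1/p]$ is locally free of rank $n$ over $R[1/p]$. It interpolates the Weil--Deligne representations of the points of $R[1/p]$, restricted to $k'(\!(t)\!)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Assume \eqref{eq:closed}. By Cramer's rule $\fM$ lies between $\sum B^\circ[\![u]\!]\bv_j$ and $W^{-1}$ times this module, so it is finitely generated. The analog of \eqref{eq:cartier} for $M'$ gives $\fM[1/p]\subset\vp'^*\fM[1/p]$.

Suppose first that $B$ is a field. Then $\fM[1/p]$ is free, and its determinant is a nonzero ideal $J$ of the ring of bounded power series with $J\subset\vp'^*J$. Comparing Weierstrass degrees shows that $J$ is the unit ideal. So the inclusion is an equality, and (F3) applies. For general $B$, lift a basis from the residue field. Its determinant is a unit, so it is a basis by Cramer's rule, and the same conclusion follows.

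Conversely, let $M'[1/p]$ be semistable, and put $\fM^\circ=\fM^{\rm st}\cap M'$. The operator $\psi_1$ preserves $\fM^\circ$ and $u\fM^\circ$. It divides pole orders by $q'$, rounding down, so $1+\psi_1$ is bijective on $M'/\fM^\circ$. By Lemma \ref{lem:vector} it is therefore surjective on $\fM^\circ$, and hence bijective on the finite $\mO$-module $\fM^\circ/u$. It kills $u\bv$, so $\bv\in\fM^\circ$. All our operators preserve the relevant exterior powers of $\fM^{\rm st}$. This gives \eqref{eq:closed} after inverting $p$, which suffices as $B^\circ$ is flat.

(2) At a closed point of $\spec R[1/p]$, part (1) gives $n$ elements of $\fM$ whose determinant $g\in R[\![u]\!]$ has $g(0)\ne0$. By Cramer's rule they are a basis of $\fM[1/g]$, and hence of $D[1/g(0)]$. The operators $q'^{\,1-n}\psi_1$, $\nabla'$ and $\widetilde g$ induce the inverse of Frobenius, the monodromy and the action of $I$.
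\end{proof}

\subsection{The special fiber}

Let $A$ be a complete noetherian local domain over $\F$, with finite residue field. By a point of the open disc we mean an element $\zeta$ of the maximal ideal of its absolute integral closure. A ratio of Weierstrass polynomials and units of $A[\![t]\!]$ has an order at each such point. For an orbit $O=\{\zeta^{q^a}:a\in\Z\}$ with $\zeta\ne0$, put
$$\deg_O(g)=\sum_{a\in\Z}q^a\ord_{\zeta^{q^a}}(g).$$
Since $\ord_\zeta\vp(g)=q\ord_{\zeta^q}(g)$, we have $\deg_O\vp(g)=\deg_O(g)$.

\begin{lemma}\label{lem:modp}
The following hold on $\mX^{K'}$.
\begin{enumerate}
\item For each $j$, the pole order of $H_i$ modulo $\fn^j$ is bounded.
\item There is a constant $c$ such that, over any $\F$-algebra $A$, some monic $P\in A[t]$ with $P\equiv t^c$ modulo $\fn$ has $PH_i$ and $P\cl H_i$ in $A[\![t]\!]$ for all $i$.
\item Over a domain $A$ as above, every orbit $O$ satisfies
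$$\sum_ii(n-i)\deg_O(H_i)\le0,$$
with equality only if $\deg_O(H_i)=0$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le i\le n$ define the universal series
$$h_i=\sum_{a=0}^{q'-1}u^a\vp'\Big(C_i(u^{q'-1-a}\,\bv_0\wedge\dots\wedge\bv_{i-1})\wedge\bv_i\wedge\dots\wedge\bv_{n-1}\Big).$$
Thus $h_0=\vp'(W)$ and $h_n=W$. On $\mX^{K'}$ all the $h_i$ lie in $A[\![u]\!]$.

We compute modulo $\lambda$. Let $\gamma=e_1\wedge\dots\wedge e_n$. By \eqref{eq:cyclic}, $\bv_0\wedge\dots\wedge\bv_{i-1}$ is a multiple of $e_{\rm top}$, and
$$g_i:=e_{\rm top}\wedge\bv_i\wedge\dots\wedge\bv_{n-1}=\pm\gamma\,v_n^{n-i}\beta^{\,i+\dots+(n-1)}.$$
Use this product to identify the line through $e_{\rm top}$ with $A(\!(u)\!)$. By \eqref{eq:psi}, $C_i$ acts on it as $g\mapsto C(G_ig)$, where $G_i=\vp'(g_i)/(g_iF_i)$. Now \eqref{eq:cartier} gives $h_i=G_iW$, so $h_i$ is distinguished.

Put $H_i'=\prod_{a<\kappa}\vp^a(H_i)$. Then $H_i=U^{\kappa-1}(H_i')$, because $U(H_i)=1$. Also $H'_{n-i}=F_i^2/(F_{i-1}F_{i+1})$, and $g_i^2/(g_{i-1}g_{i+1})=\pm\beta$ modulo $\lambda$. Hence on all of $\mX$ we have
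\begin{equation}\label{eq:mero}
H'_{n-i}=\frac{\vp'(\beta)}{\beta}\cdot\frac{h_{i-1}h_{i+1}}{h_i^2}+\lambda S_i
\end{equation}
for a universal series $S_i$.

(1) Suppose the claim holds for $j$. Then the points of $\mX^{K'}$ with $\fn^j=0$ form an affine scheme, on which $S_i$ has a pole of finite order. So both terms on the right of \eqref{eq:mero} have bounded poles modulo $\fn^{j+1}$. The same follows for $H'_{n-i}$ and $H_{n-i}$.

(2) The norm $P_1\in A[\![t]\!]$ of $h_i^2$ times a fixed power of $u$ is a denominator of $H'_{n-i}$. In characteristic $p$ we can write $P_1^{q^{\kappa-1}}=\vp^{\kappa-1}(P_2)$, and $P_2$ is then a denominator of $H_{n-i}$. Take the product over $i$, multiply by a power of $t$, and apply Weierstrass preparation.

(3) Extend $\deg_O$ to series in $u$, and to ideals of $A[\![u]\!]$, by averaging over the points above each $\zeta^{q^a}$. The extension is invariant under $\vp'$. By \eqref{eq:closed}, the elements of $\fM_i$ on the line through $e_{\rm top}$ form an ideal $J_i\subset A[\![u]\!]$ containing $W$. We have $C(G_iJ_i)\subset J_i$, so $G_iJ_i\subset\vp'^*J_i$ by \eqref{eq:cartier}. Therefore $s_i:=\deg_O(G_i)\ge0$. Moreover $s_0=s_n=0$. By \eqref{eq:mero},
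$$\kappa\deg_O(H_{n-i})=s_{i-1}+s_{i+1}-2s_i.$$
Multiplying by $i(n-i)$ and summing gives $-2\sum s_i$, which proves the claim.
\end{proof}

\begin{corollary}\label{cor:noeth}
The space $\mX^{K'}$ is an $\fn$-adic affine formal scheme, on which $\fn$ is generated by $\lambda$ and the $z_{i,m}$ with $-c\le m<0$. Its pullback to a chart $\mG$ is $\Spf R_\mG$, where $R_\mG$ is a quotient of the noetherian ring $B[\![z_{i,m}:-c\le m\le N]\!]$.
\end{corollary}

\begin{proof}
The first claim is part (1) of the lemma. By part (2), the negative coefficients of $H_i-\widetilde H_i$ satisfy a monic linear recurrence of order $c$ modulo $\lambda$, which gives the generators of $\fn$. The rest follows from Nakayama's lemma.
\end{proof}

We write $R'_N$ for $R_\mG$ when $\mG$ is the standard chart.

\begin{proposition}\label{prop:upper}
For large $N$ we have $\dim R'_N/\lambda\le r_N$.
\end{proposition}

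\begin{proof}
Let $A$ be an integral quotient of $R'_N/\lambda$. By Lemma \ref{lem:modp}(2), $z_i=H_i-\cl H_i$ is a rational function with a bounded number of poles in the disc, and with a pole of order at most $N$ at infinity. Let $a_{i,\zeta}=\ord_\zeta H_i$, so that $\sum_\zeta a_{i,\zeta}=-d_i$. Enlarge $A$ to a finite extension which contains all these zeros and poles.

Suppose that the nonzero ones lie in $o$ orbits. They are powers of $o$ elements, which topologically generate a subring $A_0$ of dimension at most $o$. The conditions $\ord_\zeta(\cl H_i+z_i)\ge a_{i,\zeta}$ and $U(z_i)=0$ are inhomogeneous linear equations over $A_0$ for the numerator of $z_i$. Let $\delta_i$ be the dimension of the solution space of the homogeneous system. The ring $A$ is finite over a completion of the $A_0$-algebra generated by the coefficients of these numerators. Hence $\dim A\le o+\sum\delta_i$.

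The homogeneous solutions form the kernel of $U$ on the sections of a line bundle $\mathcal L$ on $\PP^1$ of degree $N+d_i$. The operator $U$ maps the functions of order at least $a$ at $\zeta\ne0$ onto those of order at least $\lfloor a/q\rfloor$ at $\zeta^q$. At $0$ the same holds with $\lceil a/q\rceil$. So it maps $\vp_*\mathcal L$ onto a line bundle of degree
$$\lfloor N/q\rfloor-\lceil a_{i,0}/q\rceil-\sum_{\zeta\ne0}\lfloor a_{i,\zeta}/q\rfloor.$$
Since $U(H_i)=1$, we have $a_{i,0}\le0$ and $a_{i,\zeta}<q$. This degree is thus at least $\lfloor N/q\rfloor+p_i$, where $p_i$ counts the distinct nonzero poles of $H_i$.

This line bundle and all summands of $\vp_*\mathcal L$ have degree $N/q+O(1)$. The same is then true of the summands of the kernel, so $U$ is surjective on sections for large $N$. We obtain $\delta_i\le d_i+N-\lfloor N/q\rfloor-p_i$. Finally, by Lemma \ref{lem:modp}(3) each of the $o$ orbits contains a pole of some $H_i$, so $o\le\sum p_i$.
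\end{proof}

\subsection{The generic fiber}

Let $x\in\mX^{K'}(\mO)$ and $V=\ad^0M_x[1/p]$. Deformations of $M_x[1/p]$ with fixed determinant are controlled by the complex in degrees $0,1,2$
$$Y(V):\quad V\xrightarrow{(\vp-1,\ \nabla)}V\oplus V\xrightarrow{(a,b)\mapsto\nabla a-(q\vp-1)b}V.$$
The same holds over $\mE^\dagger$ and $\mR$. Let $T=(\ker U)^{n-1}\subset\mE^{n-1}$, and split it as $T_{\le N}\oplus T_{>N}$ by the exponent of $t$. The derivative of the normal form is a map $T[-1]\to Y(V)$.

Let $Y^\psi(V)$ be the complex obtained by replacing $\vp-1$ with $1-\psi$, and $q\vp-1$ with $1-q^{-1}\psi$. The map $(1,\psi\oplus1,q^{-1}\psi):Y(V)\to Y^\psi(V)$ is surjective, with kernel $[\nabla:\ker\psi\to\ker\psi]$. This kernel is acyclic, since $\nabla$ acts on $t^s\vp(V)$ as $s+q\nabla$. The argument also works for $V^\dagger$, on which $\nabla$ has norm less than $|p|^{-1}$ at radii close to $1$.

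\begin{proposition}\label{prop:index}
Let $\mG$ be a chart of level $N$ with $b$ parameters, and let $x$ be a closed point of $\spec R_\mG[1/p]$. The completed local ring at $x$ is a quotient of a power series ring in $h^1$ variables by $h^2$ relations, where $h^1-h^2=r_N+b$. The same holds for a chart of a product, with $r_N$ replaced by its sum over the factors.
\end{proposition}

\begin{proof}
We treat one factor, as the computation is additive. We may assume that $x$ is $L$-rational. The tangent space $T_\mG=T_{\le N}\oplus L^b$ has a bounded map to $T$, which is the projection to $T_{\le N}$ plus a map into $T_{>N}$. By Proposition \ref{prop:points} and (F2), the local ring represents the infinitesimal points of $\mG$ at which $M$ is overconvergent. Its tangent and obstruction spaces are thus $H^1$ and $H^2$ of
$$\mathcal C=\fib\big(T_\mG[-1]\to Y^\psi(V/V^\dagger)\big).$$
This complex lies in degrees $1,2,3$. We show that its cohomology is finite dimensional, that $H^3=0$, and that $h^1-h^2=r_N+b$.

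\emph{Step 1: indices.} Split each Banach space $E$ of Laurent series as $E^+\oplus E^-$ by cutting at some exponent. For $T$ we cut at $N$. Call a bounded operator \emph{admissible} if its component from the plus part to the minus part is compact. The operators $\vp$, $U$, $\partial$ and all multiplications are admissible, and so are composites and norm limits of admissible operators. Taking the component $a^-$ between minus parts respects composition modulo compact operators.

Let $Z$ be a bounded complex with admissible differential $d$ and an admissible contraction $h$. Then $(d+h)^-$ is Fredholm from the odd to the even part. Its index $\operatorname{ind}Z$ is independent of $h$, and is additive in filtrations. An automorphism congruent to a scalar has index zero. Applying one automorphism to terms of opposite parity does not change the index. In particular, in $Y(V)$ we may use any basis and any cut of $V$, and we may pass to $Y^\psi(V)$.

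\emph{Step 2: the complex $Z=\fib(T[-1]\to Y(V))$ is contractible, of index $r_N$.} Filter $V$ by the height $h$ of matrix entries. On the graded piece of height $h$, Frobenius is $q^{-h}$ times a unit-root Frobenius. If $h<0$, then $\vp-1$ and $q\vp-1$ are invertible of index zero, except that for $h=-1$ the second operator has to be looked at more closely. In that case $q\vp$ is $q^2$ times a unit-root Frobenius, so the conclusion is the same. If $h\ge2$, then $1-\psi$ and $1-q^{-1}\psi$ are congruent to $1$. So these pieces are contractible, of index zero.

The heights $0$ and $1$, together with $T$, give a direct sum over $i$. The part of the $i$-th summand coming from $Y(V)$ is the linearization, at $H=H_i$ and $\theta=1$, of the equations
$$\partial H/H+(1-q\vp)a=0,\qquad(\partial-q\vp(a))b+H\theta-\vp(\theta)=0,$$
modulo diagonal and unipotent changes of basis. As in Lemma \ref{lem:normal}, we cancel three isomorphisms of index zero: $\dot a$ against the first equation, the unipotent change of basis against $U\dot b$, and the $\ker U$ component of $\dot b$ against that of the second equation. What remains is
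$$\mE\xrightarrow{g\mapsto((\vp-1)g,\ g)}\mE\oplus\mE\xrightarrow{(\dot H/H,\ \dot\theta)\mapsto U(\dot H+H\dot\theta)-\dot\theta}\mE.$$
After cancelling $g$ against $\dot\theta$, the $i$-th summand of $Z$ becomes the split exact sequence
$$\ker U\xrightarrow{\ H_i^{-1}\ }\mE\xrightarrow{\ UH_i\ }\mE$$
in degrees $1,2,3$. For $H_i=1$ and $N=0$ its index is zero. Moving the cut to $N$ adds $N-\lfloor N/q\rfloor$. The operator $(H_i^{-1})^-$ has index $d_i$, as one sees modulo $\lambda$. This proves the claim. In particular $Y(V)\simeq T[-1]$, and so $H^3(\mathcal C)=0$.

\emph{Step 3: the overconvergent part.} Choose a basis of $V^\dagger$ and cut at $-j$, with $j$ large. Let $\pi$ be the projection to $V^-$. For $r$ close to $1$, the Gauss norms satisfy $|\psi m|_{r^q}\le C_0|m|_r$, and hence
$$|\pi\psi m|_r\le C_0\,r^{j(q-1)}|m|_r.$$
Fix one such radius $r_0$, and choose $j$ so that $q^{-1}\pi\psi$ is a contraction at $r_0$. Since $\pi\psi$ improves the radius of convergence, $1-\pi\psi$ and $1-q^{-1}\pi\psi$ are bijective on $V^\dagger\cap V^-$.

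Define a subcomplex $Y^+\subset Y^\psi(V^\dagger)$ with terms
$$\{m:(1-\psi)m\in V^+\},\qquad\{(a,b):a\in V^+,\ d(a,b)\in V^+\},\qquad V^+.$$
By these two bijections, $Y^\psi(V^\dagger)/Y^+$ is acyclic, and each term of $Y^+$ is the graph of an operator from the plus part to the minus part. These operators are compact, as they factor through the series which converge at $r_0$.

Therefore $\mathcal C$ is quasi-isomorphic to $\fib(T_\mG[-1]\to Y^\psi(V)/Y^+)$. Up to compact operators, this complex of Banach spaces is the minus part of $\fib(T[-1]\to Y^\psi(V))$, with an extra summand $L^b$ in degree $1$. By Step 2 it has finite dimensional cohomology, and $h^1-h^2=r_N+b$.
\end{proof}

\begin{proposition}\label{prop:smooth}
For each $x\in\mX^{K'}(\mO)$ there is an $N_x$ with the following property. Let $\mG$ be a chart through $x$ such that the image of $T_\mG\to T$ contains $T_{\le N_x}$. Then the completion of $R_\mG[1/p]$ at $x$ is formally smooth over the deformations of $\WD(x)$ with fixed determinant.
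\end{proposition}

\begin{proof}
Let $Y^\circ=\fib(Y(V^\dagger)\to Y(V^\dagger\otimes\mR))$. The relative obstruction space vanishes provided that
\begin{enumerate}
\item[(a)] $H^2(Y^\circ)=0$, and
\item[(b)] $H^1(Y^\circ)\to T/T_{\le N}$ is surjective for large $N$.
\end{enumerate}
The complexes $\mathcal C$ and $Y(V^\dagger\otimes\mR)$ have finite dimensional cohomology. So the group in (a) and the cokernel in (b) are finite dimensional, both over $K$ and over $K'$.

We use the following consequence of Baire's theorem. If a compact submodule of $\mO^{\mathbb N}$ spans a subspace of finite codimension in $\mO^{\mathbb N}[1/p]$, then this subspace is cut out by functionals which are continuous for the product topology. Indeed, after adding finitely many generators the quotient is a compact torsion module, so it has bounded exponent.

By restriction and corestriction, the cohomology of $Y^\circ$ is a summand of its analog over $K'$. Let $\fV=\ad^0\fM^{\rm st}$. We have $\mR'/\mE'^\dagger=u\mR'^+/u\mE'^+$, and $\nabla'$ is bijective on $u\fV\otimes\mR'^+$ by (F3). So the analog over $K'$ is $Y(u\fV)$.

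For (a), consider a continuous functional on $u\fV$ which kills the images of $\nabla'$ and $q'\vp'-1$. By the constant term of the trace pairing, it is given by some $m\in V'/\fV$, where $V'=V\otimes\mE'$, such that $\nabla'm$ and $(q'\psi'-1)m$ lie in $\fV$. By (F2), the map $H^i(Y(E^\dagger))\to H^i(Y(E))$ is bijective for $i=0$ and injective for $i=1$, for any overconvergent $E$. Hence $H^0(Y^\psi(E/E^\dagger))=0$. Applied to a Tate twist of $V'$, this gives $m\in V'^\dagger$. As $\nabla'$ is injective on $\fV\otimes\mR'/\mR'^+$, we get $m\in\fV$. So the functional is zero.

For (b), the image is spanned by the image of the compact module of cocycles in a lattice of $Y(u\fV)$. All maps involved are continuous for the product topology on bounded sets. So finitely many monomials span the cokernel, and it vanishes once $N$ exceeds their exponents.
\end{proof}

\subsection{Deformation rings with fixed inertia type}

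\begin{theorem}\label{thm:rings}
Fix $K'$ and let $N$ be large.
\begin{enumerate}
\item The $\mO$-flat quotient of $R'_N$ is noetherian and reduced. If it is nonzero, it has pure dimension $r_N+1$. Its $\cl L$-points are the points of $R_N$ which are overconvergent and semistable over $K'$.
\item The action of inertia is locally constant on $\spec R'_N[1/p]$, and the non-degenerate points are dense.
\item For a type $\tau$ which is trivial on $I_{K'}$, let $\spec R_N^\tau$ be the reduced union of the flat components with generic type $\tau$. This is independent of $K'$. The multiplicity $e(R_N^\tau/\lambda)$ is eventually constant in $N$, and it is then nonzero if and only if $\cl\rho$ has an overconvergent lift of type $\tau$.
\end{enumerate}
\end{theorem}

\begin{proof}
Propositions \ref{prop:upper} and \ref{prop:index} show that $R'_N[1/p]$ is a local complete intersection of pure dimension $r_N$, for all $N$ at least some $N_1$. Proposition \ref{prop:points} describes its points, and shows that the action of $I$ is locally constant.

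Choose a closed point on each component of $\spec R'_{N_1}[1/p]$. The ring $R'_{N_1}$ is cut out of $R'_N$ by $r_N-r_{N_1}$ equations. So a flat component of $\spec R'_N$ meets $\spec R'_{N_1}$ in dimension at least $r_{N_1}+1$. By Proposition \ref{prop:upper} it contains a flat component of $\spec R'_{N_1}$, and hence one of the chosen points. For large $N$, Proposition \ref{prop:smooth} and (F5) now show that it is generically reduced and generically non-degenerate. This proves (1) and (2), and the independence of $K'$ follows.

By the same dimension count and reducedness, $Z(R_N^\tau)$ is the proper intersection of $Z(R_{N+1}^\tau)$ with coordinate hyperplanes. The types agree, because the type is locally constant at non-degenerate points. The intersection remains proper modulo $\lambda$, so $e(R_{N+1}^\tau/\lambda)\le e(R_N^\tau/\lambda)$. Hence the multiplicity stabilizes.

Finally let $x$ be a lift of type $\tau$, defined over $\mO$. Use the chart with one parameter $y$ and $z_{i,m}=y\,z_{i,m}(x)/\lambda$ for $m>N$. It passes through $x$. For large $N$, Proposition \ref{prop:smooth} gives a component of generic type $\tau$, which has dimension at least $r_N+2$. Its intersection with $y=0$ contains a flat component of $\spec R'_N$, and this component has type $\tau$.
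\end{proof}

\section{The Breuil--M\'ezard conjecture}\label{sec:BM}

\subsection{The cycle map and the main theorem}

Let $\mZ(R_N/\lambda)$ be the free abelian group on the closed primes of $R_N/\lambda$ with noetherian quotient of dimension $r_N$. For a flat component $C$ of $\spec R'_N$, put $\red[C]=Z(\mO(C)/\lambda)$.

The number $m(\sigma,\tau)$ is independent of the choice of $\pi_\tau$, and for fixed $\sigma$ it vanishes for almost all $\tau$ \cite[\S3]{Yao}. So $\cyc_N(\sigma)=\sum_\tau m(\sigma,\tau)Z(R_N^\tau)$ is defined for large $N$. The character $\chi$ is tame, and the Serre weights factor through $\GL_n(k)$. Hence $\red:\mathrm R^\chi_L(\K)\to\mathrm R_\F^\chi(\K)$ is surjective by Brauer's theorem, and its target has finite rank.

\begin{theorem}\label{thm:main}
Let $\cl\rho$ be any parameter over $\F$. There are homomorphisms
$$\cl{\cyc}_N:\mathrm R_\F^\chi(\K)\longrightarrow\mZ(R_N/\lambda),$$
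unique for large $N$, such that every $\sigma\in\mathrm R^\chi_L(\K)$ satisfies $\red(\cyc_N(\sigma))=\cl{\cyc}_N(\red\sigma)$ for all large $N$. They send Serre weights to effective cycles.
\end{theorem}

We deduce this from the next proposition, which is proved in Subsection \ref{ss:proof}. We write $e(\underline s,Z)$ for the multiplicity of a cycle with respect to a system of parameters.

\begin{proposition}\label{prop:main}
Let $\sigma\in\mathrm R^\chi_L(\K)$, and suppose that $\red\sigma$ is a nonnegative combination of Serre weights. Let $K'$ and then $N$ be large, and assume $R'_N[1/p]\ne0$. Then
$$e\big(\underline s,\red\cyc_N(\sigma)\big)\ge0$$
for every system of parameters $\underline s$ of $R'_N/\lambda$.
\end{proposition}

\begin{proof}[Proof that Proposition \ref{prop:main} implies Theorem \ref{thm:main}]
We claim that $Z=\red\cyc_N(\sigma)$ is effective for such $\sigma$. Suppose that a component $C$ has a negative coefficient. Choose an integral curve $\gamma_1$ in $C$ which lies on no other component. By prime avoidance there is a partial system of parameters $s_2,\dots,s_{r_N}$ vanishing on $\gamma_1$. It cuts $Z$ in a cycle $\sum n_j\gamma_j$ with $n_1<0$.

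Choose $g$ vanishing on $\gamma_1$ and on no other curve in the zero locus of these parameters. Choose $g'$ in the maximal ideal vanishing on none of them, and put $s_1=g+g'^a$. As $a$ grows, $e(s_1,\gamma_1)$ tends to infinity while the other $e(s_1,\gamma_j)$ become constant. Then $e(\underline s,Z)<0$, a contradiction.

If $\red\sigma=0$, the claim applies to $\pm\sigma$ and gives $Z=0$. We may therefore define $\cl{\cyc}_N$ by lifting each Serre weight to $\mathrm R_L^\chi(\K)$.
\end{proof}

\subsection{The classical form}

By Schneider--Zink \cite{SZ} (see \cite[\S3]{Yao}), each type $\tau$ has a virtual representation $\sigma(\tau)$ with $m(\sigma(\tau),\tau')=\delta_{\tau\tau'}$ and central character $\det\tau$. It can be taken irreducible when the monodromy operator is zero. Write $\red\sigma(\tau)=\sum n_{\cl\sigma}(\tau)\cl\sigma$ and $Z_{\cl\sigma}=\cl{\cyc}_N(\cl\sigma)$.

\begin{corollary}\label{cor:classical}
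The multiplicity $\mu_{\cl\sigma}(\cl\rho)=e(Z_{\cl\sigma})\ge0$ is constant for large $N$, and it is nonzero for some $\cl\sigma$. For each $\tau$ with determinant $\chi$ and all large $N$,
$$Z(R_N^\tau/\lambda)=\sum_{\cl\sigma}n_{\cl\sigma}(\tau)Z_{\cl\sigma},\qquad e(R_N^\tau/\lambda)=\sum_{\cl\sigma}n_{\cl\sigma}(\tau)\mu_{\cl\sigma}(\cl\rho).$$
The last sum is nonzero exactly when $\cl\rho$ has a lift of type $\tau$. Moreover $\cl\rho$ has a lift of supercuspidal type.
\end{corollary}

\begin{proof}
Given Theorems \ref{thm:rings} and \ref{thm:main}, only the two existence claims need proof. A diagonal change of basis makes each $\cl f_i$ a monomial. The equation $U(\cl H_i\cl\theta_i)=\cl\theta_i$ then has the form $\theta_m=c\,\theta_{qm+d}$ on coefficients. It is preserved by Teichm\"uller lifting. The resulting lift is overconvergent by Lemma \ref{lem:ordinary}, so some $\mu_{\cl\sigma}(\cl\rho)$ is nonzero.

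Let $\vartheta$ be an affine generic character of the pro-$p$ Iwahori subgroup $I^+$. Only supercuspidal representations contain $\vartheta$ \cite[\S9]{GR}. Since $\vartheta\equiv1$ modulo $\lambda$, the reduction of $\sigma=\mathrm{Ind}_{k^\times I^+}^\K\chi\vartheta$ contains every Serre weight with central character $\chi$. Hence $\cyc_N(\sigma)\ne0$.
\end{proof}

\section{Global realization of local parameters}\label{sec:global}

\subsection{Langlands for function fields}

Let $F$ be the function field of $\PP^1_k$. Choose three rational points $v_0,v_1,v_2$ and a function $t\in F$ with a simple zero at each. This identifies each $F_{v_j}$ with $K$.

We consider open sets $X\subset\PP^1_k$ on which $t$ is invertible and \'etale. Let $\Sigma$ be the set of places outside $X$ other than the $v_j$. It contains the poles of $t$, so it is not empty. Let $\mB$ be the $p$-adically complete lift of $\mO(X)\otimes_k\F$ which is \'etale over $\mO\langle t^{\pm1}\rangle$. The operators $\vp,\partial,U$ extend to $\mB$, compatibly with expansion at the $v_j$. So Lemma \ref{lem:normal} applies to convergent $F$-isocrystals on $X$.

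\begin{theorem}[Abe, L.~Lafforgue]\label{thm:abe}
There is a bijection $\pi\mapsto M$ from cuspidal automorphic representations of $\GL_n(\mathbb A_F)$, unramified on $X$ and with central character $\chi$ of finite order, to absolutely irreducible overconvergent $F$-isocrystals of rank $n$ on $X$ with determinant $\chi|\cdot|^{-n(n-1)/2}$. The isocrystal $M$ is pure. At every place $v$ its Weil--Deligne representation is pure, and its Frobenius semisimplification corresponds to $\pi_v|\det|^{(1-n)/2}$.
\end{theorem}

See \cite{Abe,La}. The statement at ramified places follows from \cite{La} and from Deligne's theorem on compatible systems on curves, which is extended to $F$-isocrystals in \cite{CL}.

For a closed point $\fp$ of $X$, the eigenvalue of the standard Hecke operator $T_{\fp,i}$ is $q_\fp^{-i(i-1)/2}$ times the trace of Frobenius on $\bigwedge^iM$. So all these eigenvalues are units exactly when $M$ has slopes $0,\dots,n-1$ at every point of $X$, and then
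\begin{equation}\label{eq:hecke}
T_{\fp,i}\equiv(\epsilon_1\cdots\epsilon_i)(\mathrm{Frob}_\fp)\pmod p.
\end{equation}
In this case all $\theta_i$ in the normal form of $M$ are nonzero. Otherwise $M$ would decompose as a convergent isocrystal, and hence as an overconvergent one by (F2).

Let $\mathbf D$ be a central division algebra of degree $n$ over $F$, ramified exactly at $v_1$ and $v_2$. We use the Jacquet--Langlands correspondence and multiplicity one for $\mathbf D^\times$ \cite[Theorems 3.2, 3.3]{BR}. Let $\mathcal U\subset\mathbf D_{\mathbb A}^\times$ be a compact open subgroup. Let $E$ be a smooth $\mO[\mathcal U]$-module, finite over $\mO$, on which the center acts by $\chi^{-1}$. Put
$$S(E)=\{f:\mathbf D^\times\backslash\mathbf D_{\mathbb A}^\times\to E\ :\ f(zgu)=\chi(z)u^{-1}f(g)\}.$$
This is a finite sum of modules of invariants of $E$ under finite subgroups of $\mathbf D^\times/F^\times$. An element of order $p$ in such a subgroup would generate a subfield of degree $p$, which is impossible as $p\nmid n$. Hence \emph{$S$ is exact, and $S(E)$ is a direct summand of a finite sum of copies of $E$}.

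\subsection{An auxiliary parameter}

We need suitable local conditions at the ramified places of $\mathbf D$.

\begin{lemma}\label{lem:aux}
There is a parameter $\cl\rho_1$ with $\cl\epsilon_i\ne\cl\epsilon_{i+1}$ for all $i$, which has an overconvergent lift of some supercuspidal type $\tau_1$.
\end{lemma}

\begin{proof}
There is an elliptic curve over $k$ whose trace of Frobenius is $2$ \cite{Wa}. By weak approximation it is the fiber at $v_0$ of an elliptic curve over $F$ with multiplicative reduction at $v_1$ and $v_2$. The $(n-1)$-st symmetric power of its $H^1$ is irreducible. It gives a cuspidal representation with trivial central character, which transfers to $\mathbf D^\times$.

Take level $I^+$ at $v_0$, and let $\vartheta$ be an affine generic character. Since $\vartheta\equiv1$ modulo $\lambda$, exactness gives $S(\vartheta)/\lambda=S(1)/\lambda$. So there is an automorphic representation with congruent Hecke eigenvalues which is supercuspidal at $v_0$ \cite[\S9]{GR}. Its transfer to $\GL_n$ is cuspidal.

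On a small enough $X$ its isocrystal has slopes $0,\dots,n-1$, and all $\theta_i\ne0$. Its localization at $v_0$ therefore has a parameter, and we let $\cl\rho_1$ be the reduction. By \eqref{eq:hecke}, each $\cl\epsilon_i/\cl\epsilon_{i+1}$ is the square of the unit-root character of the elliptic curve. It takes the value $4$ at $\mathrm{Frob}_{v_0}$, and $4\ne1$ since $p\ge5$.
\end{proof}

From now on let $\cl\rho_0=\cl\rho$ and $\cl\rho_2=\cl\rho_1$. A subscript $j$ refers to $\cl\rho_j$.

\subsection{Building a global parameter}

\begin{proposition}\label{prop:realize}
Let $N'\ge1$. After enlarging $\F$, there are an open set $X$ and units $\cl f_1,\dots,\cl f_n$ of $\mB/\lambda$, whose ratios satisfy $U(\cl H_i)=1$, with the following properties.
\begin{enumerate}
\item At each $v_j$, the characters $\cl\epsilon_i$ are those of $\cl\rho_j$, and the $\cl H_i$ agree with those of $\cl\rho_j$ modulo $t^{N'+1}$.
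\item For each $i$, the only solutions $\theta\in\mB/\lambda$ of $U(\cl H_i\theta)=\theta$ are the constants.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\cl f_1$ with the required leading terms at the $v_j$, and choose an open set $X_0$ as above on which it is a unit. Let $A_0$ and $A_1$ be the coordinate rings of $X_0$ and $X_0\cup\{v_0,v_1,v_2\}$ over $\cl\F$.

\emph{Step 1: one index $i$.} Let $\mathbb V$ be the affine space of $H\in A_0$ with $U(H)=1$ and with the required expansions modulo $t^{N'+1}$. It is nonempty by strong approximation, since $\ker U=\bigoplus_{a=1}^{q-1}t^a\vp(A_0)$. The operator $UH$ lowers large pole orders. So the kernel and cokernel of $P_H=1-UH$ on $A_0$ have the same finite dimension. The directions of $\mathbb V$ surject onto the first order jets at every point of $X_0$. Hence we can choose $H$ with only simple zeros on $X_0$, and with $\dim\ker P_H$ minimal in $\mathbb V$. We claim that this dimension is $1$.

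Suppose that $\theta\in\ker P_H$ is not constant. By minimality, $U(g\theta)$ lies in the image of $P_H$ for every direction $g$ of $\mathbb V$. These elements form an $A_1$-module. It is nonzero, for otherwise $\theta=\vp(\theta')$, and then $\theta=U(H\theta)=\theta'$ would be constant.

So the largest $A_1$-submodule $J$ of the image of $P_H$ is nonzero. By maximality $U(HJ)\subset J$. Its orders $m_\zeta$ at the points of $X_0$ thus satisfy $q\,m_{\zeta^q}\le m_\zeta+1$, so they all vanish. Hence $A_0/J$ is supported at the $v_j$, and the cokernel of $P_H$ is a quotient of the sum of its cokernels on the three fields $\cl\F(\!(t)\!)$.

Locally $P_H$ is conjugate to $1-Uct^{-d}$ with $0\le d<q-1$. This operator is surjective unless $(c,d)=(1,0)$, in which case its cokernel has dimension $1$. That case means $\cl\epsilon_i=\cl\epsilon_{i+1}$, and it can occur only at $v_0$. So $\dim\ker P_H\le1$, a contradiction.

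\emph{Step 2: all indices.} For each $i$ choose a finite dimensional affine subspace $\mathbb V_i$ through such an $H$, whose directions have no common zero on $X_0$. Choose the $\cl H_i\in\mathbb V_i(\F_{q^a})$ independently at random, with $a$ large and divisible. With probability tending to $1$, the conclusion of Step 1 holds for each. Let $X$ be the complement in $X_0$ of the closed points below their zeros. There are boundedly many such points $w$, and each has degree $O(a)$.

Suppose that a solution of $U(\cl H_i\theta)=\theta$ has a pole above $w$. Since $U$ takes a pole of order $m$ to one of order at most $\lceil m/q\rceil$, these poles are simple. The residue of $\theta\,dt/t$ at $\zeta^q$ is $\cl H_i(\zeta)$ times its residue at $\zeta$. Hence
$$\prod_{\zeta\mid w}\cl H_i(\zeta)=1.$$
If $w$ lies below a zero of $\cl H_i$, this product is zero. If $w$ lies below a zero of another $\cl H_{i'}$, it is a nonconstant polynomial of degree $O(a)$ on $\mathbb V_i$. It then equals $1$ with probability $O(a/q^a)$. So for a suitable choice every solution is regular on $X_0$, and hence constant.
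\end{proof}

\subsection{Global deformation rings}

Fix such data. We also write $\chi$ for the Teichm\"uller lift of the global character $\prod\cl\epsilon_i$. Let $\mG^{\rm big}$ be the functor, on Artin local $\mO$-algebras $A$, of lifts $H_i\in\mB\otimes A$ of the $\cl H_i$ with $U(H_i)=1$. It is a formal affine space. As in the local case, fixing the determinant gives units $f_i$, characters $\epsilon_i$ of $\pi_1(X)$, and a module $M$. Expansion at the $v_j$ gives a map
$$\mG^{\rm big}\longrightarrow\mX_0\times\mX_1\times\mX_2,$$
compatibly with the modules $M$. The normalized Frobenius traces define functions $T_{\fp,i}$ on $\mG^{\rm big}$, which satisfy \eqref{eq:hecke}.

\begin{lemma}\label{lem:generate}
The $T_{\fp,i}$ topologically generate the ring of $\mG^{\rm big}$.
\end{lemma}

\begin{proof}
If a tangent vector modulo $\lambda$ kills all $T_{\fp,i}$, then it does not deform the characters. So $\dot H_i/\cl H_i=\vp(g)-g$ for some $g\in\mB/\lambda$. The condition $U(\dot H_i)=0$ reads $U(\cl H_ig)=g$. Hence $g$ is constant and $\dot H_i=0$.
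\end{proof}

Let $\Gamma\cong\Z_p^{\mathbb N}$ be the pro-$p$ part of $\prod_{w\in\Sigma}(\mO_w^\times)^n/\mO_w^\times$. By class field theory, the characters $\epsilon_i/[\cl\epsilon_i]$ define a character of $\Gamma$. Write $\Gamma=\Delta\times\Gamma'$ with $\Delta$ of large finite rank, and put $\Lambda=\mO[\![\Delta]\!]$. Let $\mG\subset\mG^{\rm big}$ be the locus where this character is trivial on $\Gamma'$.

\begin{proposition}\label{prop:chart}
If $\Delta$ is large enough, then $\mG$ is a chart of $\mX_0\times\mX_1\times\mX_2$ of level $N'$, with $b=\operatorname{rank}\Delta-\sum_jr_{N',j}$ parameters.
\end{proposition}

\begin{proof}
Consider the map on tangent spaces modulo $\lambda$
$$\Theta:T\mG^{\rm big}\longrightarrow\bigoplus_j\cl T_{\le N',j}\oplus\Hom(\Gamma,\F).$$
We claim that it is Fredholm of index $-\sum_jr_{N',j}$. It is a direct sum over $i$, so fix $i$ and use the coordinate $\dot H_i/\cl H_i$. The operator $U\cl H_i$ maps $\vp_*\mO_{\PP^1}$ onto $\mO(E)$, for an effective divisor $E$ supported outside $X$. Let $\mathcal K$ be its kernel. The source of $\Theta$ is $H^0(X,\mathcal K)$. Its map to the polar parts of $\mathcal K$ has index equal to the Euler characteristic of $\mathcal K$, which is $-\deg E$.

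For $w\in\Sigma$ put $P_w=(F_w/\mO_w)\otimes_k\F$. By Artin--Schreier theory $\Hom(\mO_w^\times,\F)=P_w/(\vp-1)P_w$. The map from the polar parts of $\mathcal K$ to this quotient has the same index as the map from $(\vp-1)P_w$ to the polar parts of $\mO(E)$. The latter sends $(\vp-1)g$ to $g-U(\cl H_ig)$. Since $U\cl H_i$ lowers large pole orders, its index is $\deg E_w$.

At $v_j$ we have $\deg E_{v_j}=\lfloor d_i/q\rfloor$. The $i$-th part of $\cl T_{\le N',j}$ surjects onto the polar parts of $\mathcal K$. The kernel has basis $t^m$ with $-d_i\le m\le N'$ and $q\nmid m$, so it has dimension $d_i+N'-\lfloor N'/q\rfloor-\deg E_{v_j}$. Adding these contributions proves the claim.

By strong approximation, $\Theta$ is surjective onto the first summand. So for large $\Delta$ it becomes surjective when $\Gamma$ is replaced by $\Gamma'$, and its kernel then has dimension $b$. The source and target are formal affine spaces, so the formal implicit function theorem applies.
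\end{proof}

Let $\Spf R$ be the pullback to $\mG$ of $\prod_j\mX_j^{K'}$. By Corollary \ref{cor:noeth} and Proposition \ref{prop:index}, $R$ is a noetherian $\Lambda$-algebra, and all its flat components have dimension at least $\dim\Lambda$.

\subsection{A finiteness result}

\begin{proposition}\label{prop:finite}
The ring $R$ is finite over $\Lambda$.
\end{proposition}

\begin{proof}
It suffices to show that any continuous map from $R/\mathfrak m_\Lambda$ to $A=\F'[\![s]\!]$, with $\F'$ finite, has finite image. By Lemma \ref{lem:modp}, $H_i$ is meromorphic at the $v_j$.

At $w\in\Sigma$ the character of $H_i/\cl H_i$ is unramified. So $H_i=c\,\cl H_i\,\theta/\vp(\theta)$, with $c$ a unit of $k_w\otimes A$ and $\theta\equiv1$ modulo $s$. Then $U(c\cl H_i\theta)=\theta$, which bounds the pole order of $\theta$ modulo $s^a$ independently of $a$. Thus $H_i$ is meromorphic at $w$ too. Hence it is a rational function on $\PP^1$, and its zeros and poles lie in the residue discs outside $X$.

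Call a point constant if it is defined over $\cl\F$, and define $\deg_O$ as before for Frobenius orbits of nonconstant points. In the discs above $\Sigma$, the formula for $H_i$ gives $\deg_OH_i=0$. With Lemma \ref{lem:modp}(3) this shows that
\begin{equation}\label{eq:orbit}
\sum_ii(n-i)\deg_O(H_i)\le0\qquad\text{for every }O.
\end{equation}

The coefficients, zeros and poles of the $H_i$ lie in a finitely generated field over $\cl\F$. A normal projective model of this field gives absolute values $\nu$ with a product formula. The associated height satisfies $\operatorname{ht}(\zeta^q)=q\operatorname{ht}(\zeta)$, and it vanishes only on constant points. The operator $U$ does not increase the Gauss norm at $\nu$, since it is defined over $k$ and $U(g\vp(g'))=U(g)g'$. So $U(H_i)=1$ gives $|H_i|_\nu\ge1$. By the product formula
$$0\le\sum_\nu\log|H_i|_\nu=\sum_\zeta\ord_\zeta(H_i)\operatorname{ht}(\zeta).$$
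The right side is a combination of the $\deg_O(H_i)$, with positive coefficients independent of $i$. Therefore equality holds in \eqref{eq:orbit}, and $\deg_O(H_i)=0$ for all $i$ and $O$.

The divisors supported on $O$ form the ring $\Z[Y^{\pm1}]$. Here $\vp$ acts as $qY$, and $\deg_O$ is evaluation at $1/q$. By Gauss's lemma a divisor with $\deg_O=0$ is a multiple of $1-qY$. Hence $H_i=c\,H_i^0\,\theta/\vp(\theta)$, where $H_i^0$ is defined over $\cl\F$, $c$ is a scalar, and $\theta$ has no constant zero or pole on $X$. Now $|c|_\nu=|H_i|_\nu\ge1$ for all $\nu$, so $c$ is constant.

It follows that $(\epsilon_{i+1}/\epsilon_i)(\mathrm{Frob}_\fp)=\prod_{\zeta\mid\fp}H_i(\zeta)$ is constant for every $\fp$. The determinant is fixed, so all $T_{\fp,i}$ are constant. We conclude by Lemma \ref{lem:generate}.
\end{proof}

\section{Hida families over function fields}\label{sec:hida}

Keep the notation of Section \ref{sec:global}. Write the element $\sigma$ of Proposition \ref{prop:main} as a difference $\sigma^+-\sigma^-$ of representations. Take $K'$ large enough for the three $\cl\rho_j$, for $\tau_1$, and for all $\tau$ with $m(\sigma^\pm,\tau)\ne0$.

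Call a characteristic zero point $x$ of $\prod_j\mX_j^{K'}$ \emph{relevant} if its types at $v_1$ and $v_2$ are $\tau_1$. This is an open and closed condition, since $\tau_1$ is supercuspidal. Give a relevant point the weight $m(\sigma,x)=m(\sigma,\tau)$, where $\tau$ is its type at $v_0$, and give the other points weight zero. A component has the weight of its general point.

\subsection{Automorphic forms}

For $j=1,2$, let $\sigma_j$ be an irreducible constituent of the restriction to $\mO_{\mathbf D_{v_j}}^\times$ of the Jacquet--Langlands transfer of $\pi_{\tau_1}$. By Clifford theory it occurs exactly in the irreducible representations of type $\tau_1$, and with multiplicity one.

Let $\Delta_a=\Delta/p^a\Delta$. Take the level $\mathcal U$ to be maximal outside $\Sigma$, and upper triangular modulo a large power of $w$ at each $w\in\Sigma$. The factors at $\Sigma$ act on $\mO[\Delta_a]$ through their diagonals, by the inverse of $([\cl\epsilon_i])_i$ times the tautological character. Choose lattices, and put
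$$S_a(\sigma^\pm)=S\big((\sigma^\pm\otimes\sigma_1\otimes\sigma_2)^\vee\otimes\mO[\Delta_a]\big)^{\rm ord}_{\mathfrak m}.$$
Here $\mathfrak m$ is the maximal ideal which the $\cl\epsilon_i$ define through \eqref{eq:hecke}. The ordinary part is the summand on which the double coset operators of $\mathrm{diag}(\varpi_w1_i,1_{n-i})$ are invertible, for all $i$ and $w\in\Sigma$. The module $S_a(\sigma^\pm)$ is finite free over $\mO[\Delta_a]$. The same construction attaches to each Serre weight a finite free $\F[\Delta_a]$-module $S_a(\cl\sigma)$.

\begin{lemma}\label{lem:line}
Let $\pi_w$ be irreducible and generic. Its ordinary part is nonzero if and only if the Weil--Deligne representation of $\pi_w|\det|^{(1-n)/2}$ has slopes $0,\dots,n-1$. In that case it is a line. The diagonal units act on it by the constituent characters, in order of increasing slope.
\end{lemma}

\begin{proof}
By Casselman's canonical lifting \cite[\S4]{Ca}, the finite slope part is computed by the Jacquet module for the Borel subgroup. An exponent of this module is an ordering of the constituent characters, with Frobenius eigenvalues $\alpha_1,\dots,\alpha_n$ say. The $i$-th operator acts on it by $q_w^{-i(i-1)/2}\alpha_1\cdots\alpha_i$. These are all units exactly when $\alpha_i$ has slope $i-1$.

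If the Jacquet module is nonzero, then the generic representation $\pi_w$ is induced from twists of Steinberg representations. Its exponents are the shuffles of their segments, each of which is ordered by increasing slope. When the slopes are distinct, exactly one shuffle is increasing.
\end{proof}

\subsection{Classical points}

\begin{proposition}\label{prop:classical}
Let $\nu$ be a character of $\Delta_a$.
\begin{enumerate}
\item Every relevant point $x$ of $\spec R$ above $\nu$ is non-degenerate at the $v_j$, and $R$ is \'etale over $\Lambda$ at $x$.
\item The Hecke eigensystems on $S_a(\sigma^\pm)\otimes_\nu\cl L$ are those of these points $x$, with multiplicities $m(\sigma^\pm,x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The module $M_x$ is overconvergent at the $v_j$ by Proposition \ref{prop:points}, and at $\Sigma$ by Lemma \ref{lem:ordinary}. It is therefore an overconvergent $F$-isocrystal on $X$. Indeed, choose at each boundary point an overconvergent basis congruent to the given basis modulo $\lambda$. As $H^1(\PP^1,\mO)=0$, successive approximation factors the transition matrices as one matrix over $\mB$ times local matrices of power series. This gives a basis which is overconvergent at every boundary point.

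The isocrystal $M_x$ is irreducible, since its type at $v_1$ is supercuspidal. By Theorem \ref{thm:abe} it comes from a cuspidal representation $\pi_x$, and it is pure. So $x$ is non-degenerate by (F5).

A tangent vector to the fiber at $x$ gives, by the same argument, an overconvergent deformation of $M_x$ with fixed determinant. Such deformations are controlled by the Frobenius coinvariants of $H^0_{\rm rig}(X,\ad^0M_x)$ and the Frobenius invariants of $H^1_{\rm rig}(X,\ad^0M_x)$. The first group vanishes by Schur's lemma. The second vanishes because $H^1_{\rm rig}$ has weights at least $1$ \cite{Ke4}. By uniqueness of the normal form the tangent vector is zero. So $R$ is unramified over $\Lambda$ at $x$, and the lower bound on its dimension makes it \'etale.

(2) The representation $\pi_x$ transfers to $\mathbf D^\times$. By Lemmas \ref{lem:ordinary} and \ref{lem:line}, it has an ordinary line with the right character at each $w\in\Sigma$. Its component at $v_0$ is generic. By multiplicity one, it contributes a subspace of dimension $m(\sigma^\pm,x)$. Distinct points give distinct eigensystems by Lemma \ref{lem:generate}.

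Conversely, let $\pi$ contribute. Its transfer to $\GL_n$ is supercuspidal at $v_1$, and hence cuspidal. Its isocrystal has slopes $0,\dots,n-1$ on $X$, with characters lifting the $\cl\epsilon_i$. So it has a normal form with $f_i$ lifting $\cl f_i$, and with all $\theta_i\ne0$. Rescale the basis by constants so that each $\theta_i$ is integral and nonzero modulo the maximal ideal. By Proposition \ref{prop:realize}(2) its reduction is constant. Thus $\theta_i$ is a unit, and $\pi$ comes from a point of $\mG^{\rm big}$.

By Lemma \ref{lem:line} and (F4), the characters $\epsilon_i$ on inertia at $\Sigma$ are the prescribed ones. So this point lies in $\mG$, above $\nu$. By the choice of $K'$ it is a relevant point of $\spec R$.
\end{proof}

Each flat component of $\spec R$ surjects onto $\spec\Lambda$, by Proposition \ref{prop:finite} and the bound on its dimension. So the relevant components are generically reduced and generically non-degenerate. Put
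$$Z^{\rm glob}(\sigma)=\sum_Cm(\sigma,C)[C].$$

\begin{proposition}\label{prop:globalBM}
The cycle $\red Z^{\rm glob}(\sigma)$ is effective.
\end{proposition}

\begin{proof}
For $g\in R$, let $P_{g,C}\in\Lambda[Y]$ be the characteristic polynomial of $g$ on the function field of $C$, over that of $\Lambda$. Put $P^\pm_g=\prod_CP_{g,C}^{m(\sigma^\pm,C)}$. By Lemma \ref{lem:generate} and finiteness, $g$ is a polynomial over $\Lambda$ in the $T_{\fp,i}$. This polynomial acts on $S_a(\sigma^\pm)$. Its characteristic polynomial over $\mO[\Delta_a]$ is the image of $P^\pm_g$, since the two agree at every $\nu$ by Proposition \ref{prop:classical}.

By exactness, $S_a(\sigma^\pm)/\lambda$ has a Hecke stable filtration whose graded pieces are the $S_a(\cl\sigma)$, with $\cl\sigma$ running over the constituents of $\red\sigma^\pm$. As $\red\sigma^+-\red\sigma^-$ is nonnegative, $P_g^-$ divides $P^+_g$ in $\F[\Delta_a][Y]$. These polynomials are monic and $a$ is arbitrary, so the same holds in $(\Lambda/\lambda)[Y]$.

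Let $\cl C$ be a component of $\spec R/\lambda$ of dimension $\operatorname{rank}\Delta$. Choose $g$ vanishing on $\cl C$ and on no other component. Localizing $\Lambda$ at $(\lambda)$ shows that the order of $P_g^\pm$ at $Y=0$ modulo $\lambda$ is the coefficient of $\cl C$ in $\red Z^{\rm glob}(\sigma^\pm)$, multiplied by the degree of $\cl C$ over $\Lambda/\lambda$. The divisibility now gives the claim.
\end{proof}

\subsection{Proof of the main theorem}\label{ss:proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Take $N$ so large that Theorem \ref{thm:rings} applies to the three $\cl\rho_j$, and that $R_{N,1}^{\tau_1}\ne0$. The latter is possible by Lemma \ref{lem:aux}. Let $\underline s_0=\underline s$, and choose a system of parameters $\underline s_1=\underline s_2$ of $R'_{N,1}/\lambda$. Without changing the ideals they generate, we may represent these parameters by polynomials over $\mO$ in the $z_{i,m}$ with $m\le N$.

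\emph{Step 1: the choice of $N'$.} In the ring of $\mX_j^{K'}$, let $\mathfrak a$ be the ideal generated by $\lambda$ and the $z_{i,m}$ with $m\le N$. It is finitely generated by Corollary \ref{cor:noeth}. As $\underline s_j$ is a system of parameters, there is an $a$ with
$$\mathfrak a^a\subset(\lambda,\ \underline s_j,\ z_{i,m}:m>N)+\mathfrak a^{a+1}.$$
Only finitely many of the $z_{i,m}$ are needed here. Choose $N'>N$ so that those with $m\le N'$ suffice for all $j$. Let $\underline z$ be the list of all coordinates with $N<m\le N'$ on the three factors.

\emph{Step 2: the homotopy.} Apply Section \ref{sec:global} with this $N'$. We get a chart $\mG$ of level $N'$ with parameters $y_1,\dots,y_b$. On it, the coordinates with $m>N'$ are certain functions $g_{i,m,j}$. Define a new chart over $\mO\langle y_0\rangle[\![y_1,\dots,y_b]\!]$ by replacing each $g_{i,m,j}$ with $y_0g_{i,m,j}$. Let $\widetilde R$ be the ring of the pullback of $\prod_j\mX_j^{K'}$ to this chart. By Step 1 and Nakayama's lemma, $\widetilde R$ is finite over
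$$\widetilde\Lambda=\mO\langle y_0\rangle[\![y_1,\dots,y_b,\underline z,\underline s_0,\underline s_1,\underline s_2]\!].$$
The ring $\widetilde\Lambda[1/p]$ is regular of dimension $1+b+\sum_jr_{N',j}$. By Proposition \ref{prop:index}, $\widetilde R[1/p]$ is a local complete intersection of the same dimension. So it is finite flat over $\widetilde\Lambda[1/p]$.

Let $d$ be the sum of the weights of the points of the generic fiber of this map, counted with degree and length. The weight is locally constant at non-degenerate points. By flatness, $d$ is therefore also the weighted length of any fiber whose relevant points are non-degenerate.

\emph{Step 3: the two ends.} At $y_0=1$ we recover $R$. Its relevant components are generically non-degenerate, so a general fiber there gives
$$d=e\big((y_1,\dots,y_b,\underline z,\underline s_0,\underline s_1,\underline s_2),\ \red Z^{\rm glob}(\sigma)\big).$$
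This is nonnegative by Proposition \ref{prop:globalBM}.

At $y_0=\dots=y_b=0$ and $\underline z=0$ we get the completed tensor product of the three rings $R'_{N,j}$. By Theorem \ref{thm:rings}, a general fiber there gives
$$d=e\big(\underline s,\red\cyc_N(\sigma)\big)\cdot e\big(\underline s_1,R_{N,1}^{\tau_1}/\lambda\big)^2.$$
The second factor is positive. Hence the first is nonnegative, which proves the proposition and Theorem \ref{thm:main}.
\end{proof}

\end{document}
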